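\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\newcommand{\R}{{\mathbb R}}
\newcommand{\Hn}{{\mathbb H}^n}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\av}[1]{\langle #1\rangle}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\begin{document}
\title{Non-tempered Maass forms on $O(1,n)$ from actions on trees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Gamma$ be a lattice of isometries of real hyperbolic $n$-space, with $n$ large. We prove that if $\Gamma$ acts on a real tree without a fixed point, then it carries a non-constant square-integrable Maass form with Laplace eigenvalue at most $Cn$, where $C$ is an absolute constant. This lies far below the tempered range $[(n-1)^2/4,\infty)$, and the order of magnitude is optimal. The lattice need not be arithmetic, cocompact or torsion-free, and no passage to a subgroup is needed.

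It follows that in high dimension a nearly optimal spectral gap on functions forces Serre's property FA, for $\Gamma$ and for its subgroups of small index.
\end{abstract}

\section{Introduction}
The naive Ramanujan conjecture fails for orthogonal groups of large matrix size, and it is a basic problem to understand where the non-tempered automorphic forms come from. The usual source is a lifting from a smaller group. Li, Narita and Pitale \cite{LNP} lift Maass cusp forms of level one to cusp forms on $O(1,8k+1)$ which are non-tempered at every finite place and tempered at infinity. Non-temperedness at infinity, that is, a Laplace eigenvalue in $(0,(n-1)^2/4)$ on a quotient of the hyperbolic space $\Hn$, also occurs for congruence subgroups. For this we cite Burger-Li-Sarnak \cite{BLS}, Burger-Sarnak \cite{BS} and Bergeron-Clozel \cite{BC}. All of these works depend on the arithmetic structure of the lattice.

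The archimedean question makes sense for every lattice, and $O(1,n)$ has non-arithmetic lattices for all $n\geq2$~(cf.~\cite{GPS}). One may therefore ask whether non-tempered forms can be avoided by a good choice of the lattice. For $n=2$, Hide and Magee \cite{HM} found closed surfaces of growing genus whose first eigenvalue tends to the optimal value $1/4$ (see \cite{Ma} for a survey). The fundamental groups of these surfaces act on trees. In this paper we show that in high dimension an action on a tree already forces a very strong failure of temperedness.

Let $G$ be the isometry group of $\Hn$. For a lattice $\Gamma\subset G$, let $\lambda_1(\Gamma)$ be the bottom of the non-zero spectrum of the Laplacian on $L^2(\Gamma\backslash\Hn)$.

\begin{thm}[Theorem \ref{Main-first}]\label{Intro-1}
There are absolute constants $C$ and $n_0$ with the following property. If $n\ge n_0$ and a lattice $\Gamma\subset G$ acts isometrically on an $\R$-tree without a global fixed point, then
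\[
\lambda_1(\Gamma)\le Cn .
\]
\end{thm}

The hypothesis holds whenever $\Gamma$ is a non-trivial amalgam or an HNN extension, for example for the non-arithmetic hybrids of \cite{GPS}. Nothing is assumed about the edge groups. In particular, a hypersurface representing the splitting may be far from totally geodesic and may have enormous area compared with the volume, so that it gives no useful bound for the Cheeger constant. The order $n$ cannot be lowered. Indeed, congruence lattices defined by quadratic forms satisfy $\lambda_1\ge(2n-3)/4$ for $n\ge3$ by \cite{BS}, and some of them split by Millson \cite{Mi}.

It is enough that a subgroup of small index acts on a tree. In terms of representations the result is as follows:

\begin{thm}[Theorem \ref{Main-second}]\label{Intro-2}
There are absolute constants $C',c>0$ with the following property. Let $n\ge n_0$, and suppose that a subgroup of index $m$ in $\Gamma$ acts on an $\R$-tree without a global fixed point.\\
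(1)~We have $\lambda_1(\Gamma)\le C'm^3n$.\\
(2)~If $m\le cn^{1/3}$, then $L^2(\Gamma\backslash G)$ contains a non-trivial, non-tempered, irreducible spherical representation whose spherical function is at least $e^{-4C'm^3t}$ at distance $t$.
\end{thm}

Tempered spherical functions decay essentially like $e^{-(n-1)t/2}$, whereas the rate in (2) does not depend on $n$. Recall that a group has property F$\R$ if each of its isometric actions on an $\R$-tree has a global fixed point. This implies property FA.

\begin{cor}[Corollary \ref{Cor-FA}]
Let $n\ge n_0$ and $\lambda_1(\Gamma)\ge\varepsilon n^2$. Then every subgroup of $\Gamma$ of index less than $(\varepsilon n/C')^{1/3}$ has property F$\R$.
\end{cor}

In place of a theta lift we use the energy density $\sigma$ of an equivariant harmonic map to the tree, as provided by Gromov-Schoen \cite{GS}, Korevaar-Schoen \cite{KS1}, \cite{KS2} and Sun \cite{Su}. If $\lambda_1(\Gamma)/n$ were large, $\sigma$ would be nearly constant. But a harmonic function on $\Hn$ cannot have a gradient of constant non-zero length, as one sees from Cartan's theory of isoparametric hypersurfaces \cite{Ca}. We make this obstruction quantitative by integrating quartic expressions by parts. The use of such identities to bound eigenvalues is the idea of the geometric bootstrap of Bonifacio-Hinterbichler \cite{BH}, Bonifacio \cite{Bo} and Kravchuk-Maz\'a\v{c}-Pal \cite{KMP}.

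The main difficulty is the branching of the tree. The quartic integrals can diverge along the singular set of the map, and the usual regularity estimates depend on $n$. We overcome this with a dimension-free estimate (Proposition \ref{Singular}): a neighbourhood of the singular set of width $3/\sqrt n$ has measure bounded by a constant times the variance of $\sigma$. Its proof combines Almgren's frequency function with the Friedland-Hayman inequality \cite{FH}.

Some problems are left open. We expect that $\lambda_1(\Gamma)=O(n)$ for \emph{every} lattice, and our results fall short of this. A non-arithmetic lattice always has an unbounded action on a symmetric space or a building attached to another place of its trace field. However, our argument uses that the target is one-dimensional. When $\Gamma$ is not cocompact, we also do not decide whether the forms obtained are cuspidal or residual. The constants are effective, but we have not computed them.

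The paper is organized as follows. Section \ref{Notation} fixes notation and proves a lemma on subsolutions. In Section \ref{Construction} we attach the function $\sigma$ to an action on a tree and estimate the singular set. Section \ref{Spectral} proves Theorem \ref{Intro-1}, and Section \ref{Rep} deduces the results on representations. The appendix compares the first eigenvalues of a lattice and a subgroup of finite index.

\section{Basic notations}\label{Notation}
We write $a\ll b$ or $a=O(b)$ if $|a|$ is at most an absolute constant times $b$. These constants never depend on $n$, on $\Gamma$, on the tree, or on the parameter $L$ introduced later. Throughout, $n$ exceeds a suitable absolute constant.

\subsection{Groups and the hyperbolic space}
The space $\Hn$ has curvature $-1$, and $G$ is the subgroup of index two in $O(1,n)(\R)$ preserving a sheet of the hyperboloid. For a lattice $\Gamma\subset G$ we put $M:=\Gamma\backslash\Hn$ and normalize the Riemannian measure $\mu$ on $M$ to have total mass one. Integrals without a domain are taken over $M$ with respect to $\mu$. Functions and tensors on $M$ are $\Gamma$-invariant ones on $\Hn$. Since $\Gamma$ has a torsion-free subgroup of finite index, torsion causes no trouble in integration by parts.

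We denote by $B_r(z)$ and $S_r(z)$ the ball and the sphere of radius $r$ about $z$ in $\Hn$. The area $s(r)$ of $S_r(z)$ is a constant multiple of $\sinh^{n-1}r$.

\subsection{Covariant derivatives}
We use orthonormal frames and sum over repeated indices. Tensors carry the Hilbert-Schmidt norm, and $\Delta:=\nabla_k\nabla_k$. The operator $R_{lk}:=\nabla_l\nabla_k-\nabla_k\nabla_l$ acts on vectors by
\begin{equation}\label{curv}
(R_{lk}V)_i=\delta_{ki}V_l-\delta_{li}V_k,
\end{equation}
and on tensors as a derivation. For any tensor $S$ we have
\begin{equation}\label{comm}
\Delta\nabla_kS=\nabla_k\Delta S-(n-1)\nabla_kS+2R_{lk}\nabla_lS,
\end{equation}
where the last $R_{lk}$ acts only on the indices of $S$.

\subsection{Automorphic forms}
By a Maass form we mean an eigenfunction of $-\Delta$ in $L^2(M)$. The spectrum below $(n-1)^2/4$ is discrete, so $\lambda_1=\lambda_1(\Gamma)$ is the eigenvalue of a Maass form when it lies in that range. In all cases
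\begin{equation}\label{Poincare}
\lambda_1\Var(F)\le\int|\nabla F|^2,\qquad \Var(F):=\int F^2-\Big(\int F\Big)^2,
\end{equation}
for real $F\in W^{1,2}(M)$.

\begin{lem}\label{Subsolution}
Let $f\ge0$ be continuous on $M$ with $\int f^2=1$. Suppose that on $\{f>0\}$ it is smooth and satisfies $\Delta f\ge-\kappa f$, where $0<8\kappa\le\lambda_1$. Then $\int f^4\le2$ and $\Var(f^2)\le8\kappa/\lambda_1$. Moreover, for every bounded Lipschitz function $\psi$,
\begin{equation}\label{Cacc}
\int\psi^2|\nabla f^2|^2\le\int(4\kappa\psi^2+8|\nabla\psi|^2)f^4 .
\end{equation}
\end{lem}
\begin{proof}
Letting $\epsilon\to0$ in $\max(f,\epsilon)$, we see that $f\in W^{1,2}_{\rm loc}$ and that $\Delta f\ge-\kappa f$ weakly on $M$. Put $f_K:=\min(f,K)$ and $F:=ff_K$. We have
\[
\nabla(ff_K^2)\cdot\nabla f\ge\tfrac34|\nabla F|^2,\qquad ff_K^2|\nabla f|\le F|\nabla F| .
\]
For compactly supported $\psi$, testing against $\psi^2ff_K^2$ therefore gives
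\[
\int\psi^2|\nabla F|^2\le\int(4\kappa\psi^2+8|\nabla\psi|^2)F^2 .
\]
As $M$ is complete and $F\in L^2$, this extends to all bounded Lipschitz $\psi$. Taking $\psi=1$ and using \eqref{Poincare}, we get $\Var(F)\le(4\kappa/\lambda_1)\int F^2\le\frac12\int F^2$. Since $\int F\le1$, it follows that $\int F^2\le2$. Now let $K\to\infty$.
\end{proof}

\section{An automorphic function attached to a tree}\label{Construction}
In this section and the next, $\Gamma$ acts on an $\R$-tree without a global fixed point.

\subsection{Harmonic maps to trees}
A map is called harmonic if it is locally energy minimizing. Such a map is locally Lipschitz~(cf.~\cite{KS1}).

\begin{prop}\label{Existence}
There are a complete $\R$-tree $\cT$ with an isometric $\Gamma$-action and a non-constant equivariant harmonic map $u:\Hn\to\cT$ with $\int|du|^2<\infty$.
\end{prop}
\begin{proof}
Let $\cT$ be the completion of the given tree, and let $\Gamma_0\subset\Gamma$ be torsion-free, normal and of finite index. Since $\Gamma$ is finitely generated and has no fixed point, some element of $\Gamma_0$ acts hyperbolically. Hence $\Gamma_0$ fixes at most two ends. If it fixes two, we replace $\cT$ by the $\Gamma$-invariant line joining them. If it fixes exactly one, so does $\Gamma$, and we replace $\cT$ by $\R$ with the translation action given by the Busemann character. We may thus assume that $\cT=\R$ or that $\Gamma_0$ fixes no end. There is still no fixed point.

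A cusp subgroup of $\Gamma_0$ is a Bieberbach group, so it fixes a point or preserves a line in $\cT$. In either case there is an equivariant affine map from $\R^{n-1}$ to that point or line. Extend it to the horoball $\{(x,y)\mid y\ge y_0\}$ independently of $y$. Its energy on the cusp is a multiple of $\int_{y_0}^\infty y^{2-n}dy<\infty$. Interpolating with a Lipschitz equivariant map on the compact part~(cf.~\cite[Section 2.6]{KS1}), we obtain a $\Gamma_0$-equivariant map of finite energy.

There is then a $\Gamma_0$-equivariant map $u_0$ of least energy. For $\cT=\R$ this is the Dirichlet principle. For an action without a fixed end it is the existence theorem of \cite[Section 2.3]{KS2}. Let $u$ be the pointwise barycenter of the maps $\gamma^{-1}u_0\gamma$ with $\gamma\in\Gamma/\Gamma_0$. It is $\Gamma$-equivariant, hence non-constant, and it has least energy by convexity.
\end{proof}

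We scale the metric of $\cT$ so that the energy density $\sigma:=|du|^2$ satisfies $\int\sigma=1$. For $z\in\Hn$ we put
\[
D(r):=\int_{B_r(z)}\sigma,\qquad H(r):=\int_{S_r(z)}d(u,u(z))^2 .
\]
By Sun \cite{Su}, $u$ locally takes its values in a finite subtree. The following results of \cite[Sections 2, 3, 5, 6]{GS} are therefore available.
\begin{enumerate}
\item The map $u$ is stationary under variations of the domain, and $\Delta\, d(u,p)^2\ge2\sigma$ weakly for each $p\in\cT$. For $r\le1$, the supremum of $\sigma$ on $B_{r/2}(z)$ is at most a constant depending on $n$ times its mean on $B_r(z)$.
\item The order $\alpha(z):=\lim_{r\to0}rD(r)/H(r)$ exists and is at least one. There is a non-constant harmonic map, homogeneous of degree $\alpha(z)$, from $\R^n$ to a finite union of rays with a common vertex.
\item If $\alpha(z)=1$, then near $z$ the map $u$ takes values in a segment. It is given there by a harmonic function with non-zero gradient.
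\end{enumerate}
We call $Z:=\{z\mid\alpha(z)>1\}$ the singular set. It is closed and $\Gamma$-invariant.

\subsection{The singular set}
\begin{lem}\label{Order}
For $z\in Z$ we have $\alpha(z)\ge4/3$.
\end{lem}
\begin{proof}
Consider the homogeneous map of degree $\alpha(z)$. If its image lies in two rays, it is a harmonic polynomial, and $\alpha(z)\ge2$. Otherwise the preimage of some open ray is a non-empty cone containing at most one third of the unit sphere. The map is a positive homogeneous harmonic function on this cone and vanishes on its boundary. Friedland and Hayman \cite{FH} prove, in every dimension, that such a function on a cone of proportion at most $S\in[1/4,1)$ has degree at least $2(1-S)$. Take $S=1/3$.
\end{proof}

Let $m_\rho F(z)$ be the mean of $F$ on $S_\rho(z)$, and put
\[
K_rF(z):=\frac1r\int_r^{2r}m_\rho F(z)\,d\rho,\qquad R:=\frac1{10}.
\]

\begin{lem}\label{Drop}
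There is an absolute constant $r_0\in(0,R/3)$ such that
\[
K_{r_0}\sigma(z)\le\tfrac12K_R\sigma(z)\qquad\text{for all }z\in Z .
\]
Furthermore $\sigma$, defined to be $0$ on $Z$, is continuous.
\end{lem}
\begin{proof}
Let $\rho$ be the distance from $z$. The field $\sinh\rho\,\partial_\rho$ has covariant derivative $\cosh\rho$ times the identity. Stationarity thus gives, for almost every $r$,
\begin{equation}\label{Pohozaev}
\sinh r\Big(D'(r)-2\int_{S_r(z)}|\partial_\rho u|^2\Big)=(n-2)\int_{B_r(z)}\sigma\cosh\rho .
\end{equation}
In particular
\begin{equation}\label{Dmono}
(n-2)D(r)\le D'(r)\sinh r .
\end{equation}
It follows that
\[
\int_{B_r(z)}\sigma\cosh\rho=D(r)\cosh r-\int_0^rD(\rho)\sinh\rho\,d\rho\ge\Big(\cosh r-\frac{\sinh^2r}{n-2}\Big)D(r).
\]
Put $J(r):=\frac12\int_{S_r(z)}\partial_\rho\, d(u,u(z))^2$. Then
\[
H'=(n-1)H\coth r+2J,\qquad J\ge D,\qquad J^2\le H\int_{S_r(z)}|\partial_\rho u|^2 .
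\]
Inserting these into \eqref{Pohozaev}, we get $D'/D\ge2J/H+(n-2)\coth r-\sinh r$. The frequency $N(r):=D(r)\sinh r/H(r)$ therefore satisfies $(\log N)'\ge-\sinh r$. By Lemma \ref{Order},
\[
N(r)\ge\tfrac43e^{1-\cosh r}.
\]
Let $I(r):=H(r)/s(r)$. For $r\le2R$ we obtain $N(r)\ge1$ and
\begin{equation}\label{Imono}
I'(r)\ge\frac{2D(r)}{s(r)}=\frac{2N(r)}{\sinh r}I(r)\ge\frac{5}{2r}I(r).
\end{equation}

We compare $I$ with the means of $\sigma$. For almost every $\rho\in[R,2R]$, the bound $N\ge1$ and \eqref{Dmono} give
\[
I(R)\le I(\rho)\le\frac{\sinh^2\rho}{n-2}\,m_\rho\sigma(z).
\]
Hence $I(R)\ll K_R\sigma(z)/n$. Next let $r<R/3$. If $t\ge r$ and $t\le\rho\le t+r/n$, then $s(\rho)\ll s(t)$. The first inequality in \eqref{Imono} thus gives
\[
I(3r)\ge2\int_r^{2r}m_t\sigma(z)\int_t^{3r}\frac{s(t)}{s(\rho)}\,d\rho\,dt\gg\frac{r^2}{n}K_r\sigma(z).
\]
By \eqref{Imono} we also have $I(3r)\le(3r/R)^{5/2}I(R)$. The factors $n$ cancel, and $K_r\sigma(z)\ll r^{1/2}K_R\sigma(z)$. This proves the first assertion.

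Finally, $N(r)$ is bounded and $I(r)/r^2\to0$ as $r\to0$. So the mean of $\sigma$ on $B_r(z)$ tends to zero, and so does its supremum on $B_{r/2}(z)$.
\end{proof}

Let $d_Z$ be the distance to $Z$, with $d_Z=\infty$ if $Z$ is empty. We put
\[
\delta:=n^{-1/2},\qquad U:=\{d_Z\le3\delta\}\subset M,\qquad v:=\int(\sigma-1)^2 .
\]

\begin{prop}\label{Singular}
We have $\mu(U)\ll v$ and $\int_U\sigma^2\,d\mu\ll v$.
\end{prop}
\begin{proof}
Put $\widetilde KF(x):=\int_0^1m_\rho F(x)\,d\rho$. We claim that
\begin{equation}\label{Shift}
|K_rF(z)|^2\ll\widetilde K(F^2)(x)\qquad\text{if }r\in\{r_0,R\}\text{ and }t:=d(x,z)\le3\delta .
\end{equation}
Let $y\in S_\rho(z)$ with $r\le\rho\le2r$, let $\theta$ be the angle at $z$ between $x$ and $y$, and let $\rho':=d(x,y)$. Then $\rho'\le1$ and
\[
\cosh\rho'=\cosh\rho\cosh t-\sinh\rho\sinh t\cos\theta .
\]
Hence $\sinh\rho'/\sinh\rho=1+O(t|\cos\theta|+t^2)$, and
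\[
s(\rho')/s(\rho)\le\exp\big(O(1+\sqrt n\,|\cos\theta|)\big).
\]
On the sphere, $\sqrt n\cos\theta$ has Gaussian tails uniformly in $n$. So the mean of $s(\rho')/s(\rho)$ over $y\in S_\rho(z)$ is $O(1)$. On the annulus $r\le\rho\le2r$, the kernels of $K_r$ at $z$ and of $\widetilde K$ at $x$ are $k=1/(rs(\rho))$ and $\tilde k=1/s(\rho')$. We have just shown that the integral of $k^2/\tilde k$ over the annulus is $O(1)$. The Cauchy-Schwarz inequality gives \eqref{Shift}.

For $z\in Z$, Lemma \ref{Drop} shows that one of $K_{r_0}\sigma(z)$ and $K_R\sigma(z)$ differs from $1$ by at least $1/3$. By \eqref{Shift} with $F=\sigma-1$, we get $\widetilde K((\sigma-1)^2)\gg1$ on $U$. Since $\widetilde K$ preserves integrals over $M$, we conclude that $\mu(U)\ll v$. The second bound follows from $\sigma^2\le2+2(\sigma-1)^2$.
\end{proof}

\subsection{Integration by parts off the singular set}
From now until the end of Section \ref{Spectral} we assume that
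\begin{equation}\label{Hyp}
\lambda_1\ge Ln,\qquad L\ge8 .
\end{equation}
Off $Z$, the form $\omega:=du$ is closed and coclosed, and it is defined up to sign. Expressions which are even in $\omega$ are well-defined and $\Gamma$-invariant. By \eqref{curv} we have $\Delta\omega=-(n-1)\omega$, so $\Delta|\omega|\ge-n|\omega|$. Lemma \ref{Subsolution} applies to $f=\sqrt\sigma$ with $\kappa=n$ and gives
\begin{equation}\label{First}
\int\sigma^2\le2,\qquad v\le8/L .
\end{equation}
We introduce
\[
\chi:=\min\big(1,\max(0,d_Z/\delta-1)\big),\qquad \av F:=\int\chi F,\qquad\Theta:=\sum_{k=0}^3n^{-k}|\nabla^k\omega|^2 .
\]
The gradient of $\chi$ is supported on $V:=\{\delta\le d_Z\le2\delta\}$ and has length at most $\sqrt n$.

\begin{lem}\label{Parts}
(1)~We have $\int_V\Theta^2d\mu\ll v$ and $\int_{\{d_Z\ge\delta\}}\Theta^2d\mu\ll1$.\\
(2)~Let $\xi$ be a smooth $\Gamma$-invariant vector field off $Z$. If $|\xi|\ll n^{j-1/2}\Theta^2$ and $\chi\dv\xi$ is integrable, then $\av{\dv\xi}=O(n^jv)$.
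\end{lem}
\begin{proof}
Put $g_k:=|\nabla^k\omega|^2$. By \eqref{comm} and induction, for $k\le3$ the tensor $\Delta\nabla^k\omega$ is the image of $\nabla^k\omega$ under a parallel endomorphism of norm $O(n)$. Hence
\[
\Delta g_k=2g_{k+1}+O(ng_k).
\]
Let $0\le\eta\le1$ have compact support $\Omega$ in $M$, disjoint from $Z$, with $|\nabla\eta|\ll\sqrt n$. Let $k\le2$. Testing the inequalities for $g_k$ and $g_{k+1}$ against $\eta^2g_k$ and $\eta^6g_{k+1}$, we get
\[
\int\eta^2|\nabla g_k|^2\ll n\int_\Omega g_k^2,\qquad\int\eta^6|\nabla g_{k+1}|^2\ll n\int\eta^4g_{k+1}^2 .
\]
Multiplying the equation for $g_k$ by $\eta^4g_{k+1}$ and integrating by parts, we obtain
\begin{align*}
\int\eta^4g_{k+1}^2&\ll\int\big(\eta^4|\nabla g_{k+1}||\nabla g_k|+\sqrt n\,\eta^3g_{k+1}|\nabla g_k|+n\eta^4g_kg_{k+1}\big)\\
&\ll n\Big(\int\eta^4g_{k+1}^2\Big)^{1/2}\Big(\int_\Omega g_k^2\Big)^{1/2}.
\end{align*}
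Thus $\int\eta^4g_{k+1}^2\ll n^2\int_\Omega g_k^2$. By exhaustion this also holds when $\Omega$ is not compact. We apply it at most three times, enlarging the set by $\delta/4$ each time. Starting from $V$ we stay inside $U\setminus Z$, and starting from $\{d_Z\ge\delta\}$ we stay off $Z$. Since $g_0=\sigma$, assertion (1) follows from Proposition \ref{Singular} and \eqref{First}.

The field $\chi\xi$ and its divergence are integrable on the complete space $M$. Hence $\av{\dv\xi}=-\int\nabla\chi\cdot\xi$, and (2) follows from (1).
\end{proof}

In every application below, $|\dv\xi|$ is at most a constant depending on $n$ times $\Theta^2$. The integrability condition then follows from (1).

\section{Spectral theory for the energy density}\label{Spectral}
\subsection{Local identities}
Off $Z$ we define symmetric matrices
\[
A:=\nabla\omega,\quad B_k:=\nabla_kA,\quad T:=A^2,\quad P:=B_kB_k,\quad\Pi:=\sigma1_n-\omega\otimes\omega,\quad W:=T-\Pi,
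\]
and $(E_k)_{ij}:=\delta_{ki}\omega_j+\delta_{kj}\omega_i$. We also put
\[
\tau:=\tr T,\qquad q:=|T|^2=\tr A^4,\qquad X:=\tr(A^2B_kB_k),\qquad Y:=\tr(AB_kAB_k).
\]
We have $\tr A=0$, $\nabla\sigma=2A\omega$ and $|\Pi|^2=(n-1)\sigma^2$. Moreover
\begin{equation}\label{XY}
|Y|\le X,\qquad|\nabla T|^2=2X+2Y,\qquad E_kE_k=\sigma1_n+(n+2)\,\omega\otimes\omega .
\end{equation}

\begin{lem}
The following identities hold off $Z$.
\begin{gather}
\nabla_kA_{ij}-\nabla_iA_{kj}=\delta_{ij}\omega_k-\delta_{kj}\omega_i,\label{Codazzi}\\
\Delta A=-2nA,\qquad\Delta B_k=-3(n+1)B_k+F_k,\quad\text{where }F_k:=4\omega_k1_n-2nE_k,\label{LapAB}\\
\Delta\sigma=2\tau-2(n-1)\sigma,\qquad\Delta T=2P-4nT,\qquad\Delta q=8X+4Y-8nq,\label{LapT}\\
\dv T=\tfrac14\nabla\Delta\sigma+\tfrac12\nabla\sigma,\label{divT}\\
\tfrac12\nabla^2\sigma=\nabla_\omega A+W .\label{Riccati}
\end{gather}
\end{lem}
\begin{proof}
Equation \eqref{Codazzi} is \eqref{curv} applied to $\omega$. Its trace gives $\dv A=-(n-1)\omega$. Using these we find
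\[
(R_{lk}\nabla_l\omega)_i=-A_{ki},\qquad R_{lk}\nabla_lA=-2B_k-nE_k+2\omega_k1_n .
\]
So \eqref{LapAB} follows from \eqref{comm}, and \eqref{LapT} from the Leibniz rule. Next,
\[
(\dv T)_j=-(n-1)(A\omega)_j+A_{ik}\nabla_iA_{jk}=\tfrac12\nabla_j\tau-(n-2)(A\omega)_j ,
\]
which gives \eqref{divT}. Finally $\frac12\nabla_i\nabla_j\sigma=T_{ij}+\omega_k\nabla_iA_{kj}$, and \eqref{Codazzi} gives \eqref{Riccati}.
\end{proof}

\subsection{Consequences of a large spectral gap}
From here on $L$ exceeds a sufficiently large absolute constant. We put $\cD:=\av{(\Delta\sigma)^2}$. All the averages below are finite by Lemma \ref{Parts} (1).

\begin{lem}\label{Low}
We have
\[
v\ll\frac{\cD}{L^2n^2},\qquad\av{|\nabla\sigma|^2}\ll\frac{\cD}{Ln},\qquad\av{|\nabla^2\sigma|^2}\ll\cD .
\]
\end{lem}
\begin{proof}
Apply \eqref{Cacc} with $\psi=1$ on $\{d_Z\le2\delta\}$, $\psi=0$ off $U$ and $|\nabla\psi|\le\sqrt n$. By Proposition \ref{Singular},
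\begin{equation}\label{Near}
\int_{\{d_Z\le2\delta\}}|\nabla\sigma|^2d\mu\ll nv .
\end{equation}
Hence \eqref{Poincare} gives $Lnv\le\av{|\nabla\sigma|^2}+O(nv)$. Using \eqref{Near} again,
\[
\av{|\nabla\sigma|^2}=-\av{(\sigma-1)\Delta\sigma}-\int(\sigma-1)\nabla\sigma\cdot\nabla\chi\le\sqrt{v\cD}+O(nv).
\]
These two inequalities prove the first two bounds. The field $(\nabla^2\sigma)\nabla\sigma-(\Delta\sigma)\nabla\sigma$ is $O(n^{3/2}\Theta^2)$, and its divergence is $|\nabla^2\sigma|^2-(\Delta\sigma)^2-(n-1)|\nabla\sigma|^2$. Lemma \ref{Parts} with $j=2$ gives the third bound.
\end{proof}

\begin{lem}\label{High}
We have
\begin{equation}\label{Schatten}
\av{2X+Y}=2n\av q+O(n^3v),\qquad\av{|\nabla T|^2}\le4n\av q+O(n^3v),
\end{equation}
and $\cD\ll\av q/L$.
\end{lem}
\begin{proof}
Since $|\nabla q|\ll n^{5/2}\Theta^2$, the equality follows from \eqref{LapT} and Lemma \ref{Parts}. The inequality then follows from \eqref{XY}.

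The field $\xi_i:=T_{jk}\nabla_jT_{ik}-T_{ik}(\dv T)_k$ is $O(n^{5/2}\Theta^2)$, in view of \eqref{LapT} and \eqref{divT}. By \eqref{curv},
\[
\dv\xi=\nabla_iT_{jk}\nabla_jT_{ik}-|\dv T|^2-\big(n|T|^2-(\tr T)^2\big)\le|\nabla T|^2-|\dv T|^2 .
\]
Hence $\av{|\dv T|^2}\ll n\av q+n^3v$. By \eqref{divT},
\[
\av{|\nabla\Delta\sigma|^2}\ll n\av q+n^3v+\av{|\nabla\sigma|^2}.
\]
We now apply \eqref{Poincare} to $\chi\Delta\sigma$. Its mean is $-\int\nabla\chi\cdot\nabla\sigma=O(nv)$, by \eqref{Near} and $\mu(V)\ll v$. Also $\int_V(\Delta\sigma)^2d\mu\ll n^2v$ by Lemma \ref{Parts} (1). As $v\le1$, we obtain
\[
\cD\le\int(\chi\Delta\sigma)^2+O(n^2v)\ll\frac{\av{|\nabla\Delta\sigma|^2}}{Ln}+n^2v\ll\frac{\av q}{L}+\frac{\cD}{L^2},
\]
where the last step uses Lemma \ref{Low}. The last term can be absorbed into the left side.
\end{proof}

The next result says that $A^2$ is close to $\sigma$ times the projection onto $\omega^\perp$.

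\begin{prop}\label{Involution}
We have
\[
n\ll\av q\ll n,\qquad\av{|W|^2}\ll\frac nL,\qquad v\ll\frac1{L^3n},\qquad\av{|\nabla\sigma|^2}\ll1,\qquad\av{|\nabla T|^2}\ll n^2 .
\]
\end{prop}
\begin{proof}
Since $\tr A=\dv\omega=0$, we have
\[
\tr(W\nabla_\omega A)=\dv\Big(\big(\tfrac13\tr A^3+A(\omega,\omega)\big)\omega\Big)-\tfrac12|\nabla\sigma|^2 .
\]
The field on the right is even in $\omega$ and is $O(n^{3/2}\Theta^2)$. Pairing \eqref{Riccati} with $W$ therefore gives
\[
\av{|W|^2}=\tfrac12\av{\tr(W\nabla^2\sigma)}+\tfrac12\av{|\nabla\sigma|^2}+O(n^2v).
\]
By Lemmas \ref{Low} and \ref{High}, we get $\av{|W|^2}\ll\cD\ll\av q/L$.

Proposition \ref{Singular} and \eqref{First} give $\frac12\le\av{\sigma^2}\le2$, so $\av{|\Pi|^2}$ is comparable to $n$. Since $q=|\Pi+W|^2$, the triangle inequality shows that $\av q$ is comparable to $n$. Thus $\cD\ll n/L$, and the remaining bounds follow from Lemma \ref{Low} and \eqref{Schatten}.
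\end{proof}

We need one more derivative of $T$.

\begin{lem}\label{Second}
We have $\av{|\Delta T|^2}\ll n^3$.
\end{lem}
\begin{proof}
Put $p:=\av{|P|^2}$. By \eqref{LapT} it suffices to show that $p\ll n^3$. By \eqref{LapAB} we have, as quadratic forms,
\[
\Delta P\ge-6(n+1)P+B_kF_k+F_kB_k\ge-(7n+6)P-n^{-1}F_kF_k .
\]
From \eqref{XY} we get $|F_kF_k|\ll n^3\sigma$. Since $P\ge0$, it follows that $-\tr(P\Delta P)$ is bounded above by $O(n|P|^2+n^3\sigma^2)$. The field $\tr(P\nabla P)$ is $O(n^{9/2}\Theta^2)$. Hence
\[
\av{|\nabla P|^2}\ll np+n^3+n^5v\ll np+n^4 .
\]
The field $\tr(P\nabla T)$ is $O(n^{7/2}\Theta^2)$. Pairing $2P=\Delta T+4nT$ with $P$ and using Proposition \ref{Involution}, we find
\[
2p=-\av{\nabla P\cdot\nabla T}+4n\av{\tr(PT)}+O(n^4v)\ll n\sqrt{np+n^4}+n^{3/2}\sqrt p+n^3 .
\]
This implies $p\ll n^3$.
\end{proof}

\subsection{The bound for the first eigenvalue}
\begin{thm}\label{Main-first}
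There are absolute constants $C$ and $n_0$ such that $\lambda_1(\Gamma)\le Cn$ whenever $n\ge n_0$ and $\Gamma$ acts on an $\R$-tree without a global fixed point.
\end{thm}
\begin{proof}
We assume \eqref{Hyp} and estimate $\av{|\nabla T|^2}$ from both sides.

For the upper bound, write $T=W+\Pi$. We have $|\nabla\Pi|^2\ll n|\nabla\sigma|^2+\sigma\tau$ and $\av{\sigma\tau}\le n\av{\Theta^2}\ll n$. Hence $\av{|\nabla\Pi|^2}\ll n$. The field $\tr(W\nabla T)$ is $O(n^{5/2}\Theta^2)$. Proposition \ref{Involution} and Lemma \ref{Second} therefore give
\begin{equation}\label{Upper}
\av{|\nabla T|^2}=-\av{\tr(W\Delta T)}+\av{\nabla\Pi\cdot\nabla T}+O(n^3v)\ll n^2\big(L^{-1/2}+n^{-1/2}\big).
\end{equation}

For the lower bound, note that by \eqref{Codazzi} the tensor $S_{kij}:=(B_k+E_k)_{ij}$ is symmetric in all three indices. At a given point, choose a frame in which $A$ is diagonal with entries $a_1,\dots,a_n$. For tensors $Q_{kij}$ symmetric in $i,j$, put
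\[
\|Q\|_1^2:=\sum a_i^2Q_{kij}^2,\qquad\|Q\|_2^2:=\sum(a_i+a_j)^2Q_{kij}^2 .
\]
Then $\|Q\|_2\le2\|Q\|_1$, $\|B\|_1^2=X$ and $\|B\|_2=|\nabla T|$. The inequality
\[
(a_i+a_j)^2+(a_j+a_k)^2+(a_k+a_i)^2\ge a_i^2+a_j^2+a_k^2
\]
and the symmetry of $S$ show that $\|S\|_1\le\|S\|_2$. Hence $\sqrt X\le|\nabla T|+3\|E\|_1$. By \eqref{XY},
\[
\av{\|E\|_1^2}=\av{\sigma\tau}+\tfrac14(n+2)\av{|\nabla\sigma|^2}\ll n .
\]
On the other hand, \eqref{Schatten} and Proposition \ref{Involution} give $3\av X\ge2n\av q-O(n^2/L^3)\gg n^2$. For large $n$ we conclude that $\av{|\nabla T|^2}\gg n^2$.

This contradicts \eqref{Upper} once $L$ and $n$ exceed absolute constants. So \eqref{Hyp} fails for some absolute $L=C$ and all $n\ge n_0$.
\end{proof}

\section{Representations generated by the Maass forms}\label{Rep}
We enlarge $n_0$ so that $Cn<(n-1)^2/4$ for $n\ge n_0$.

\begin{thm}\label{Main-second}
There are absolute constants $C',c>0$ with the following property. Let $n\ge n_0$, and suppose that a subgroup $\Gamma'$ of index $m$ in $\Gamma$ acts on an $\R$-tree without a global fixed point.
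\begin{enumerate}
\item We have $\lambda_1(\Gamma)\le C'm^3n$.
\item If $m\le cn^{1/3}$, then $L^2(\Gamma\backslash G)$ contains a non-trivial, non-tempered, irreducible spherical representation whose spherical function is at least $e^{-4C'm^3t}$ at distance $t$.
\end{enumerate}
\end{thm}
\begin{proof}
The first assertion follows from Theorem \ref{Main-first} for $\Gamma'$ and Proposition \ref{Descent} below.

If $c$ is small enough, then $\lambda_1(\Gamma)<(n-1)^2/4$. So $\lambda_1(\Gamma)$ is the eigenvalue of a Maass form, and we can write it as $a(n-1-a)$ with $0<a<(n-1)/2$. We have $a\le2\lambda_1(\Gamma)/(n-1)\le4C'm^3$. The Maass form generates an irreducible spherical complementary series representation of $G$. Its spherical function at distance $t$ is the mean of $(\cosh t-\sinh t\cos\theta)^{-a}$ over the unit sphere, which is at least $e^{-at}$.
\end{proof}

The first assertion gives at once:

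\begin{cor}\label{Cor-FA}
Let $n\ge n_0$ and $\lambda_1(\Gamma)\ge\varepsilon n^2$. Then every subgroup of $\Gamma$ of index less than $(\varepsilon n/C')^{1/3}$ has property F$\R$.
\end{cor}

For closed manifolds we obtain many non-tempered forms.

\begin{cor}
Let $M$ be a closed hyperbolic manifold of dimension $n\ge n_0$ whose fundamental group does not have property F$\R$. Then its $k$-th non-zero eigenvalue satisfies $\lambda_k\ll k^2n$. In particular, the number of eigenvalues in $(0,(n-1)^2/4)$, counted with multiplicity, is $\gg\sqrt n$.
\end{cor}
\begin{proof}
Let $h$ be the Cheeger constant of $M$. The improved Cheeger inequality for closed manifolds \cite{Li} states that $h\ll k\lambda_1/\sqrt{\lambda_k}$. Since the Ricci curvature is at least $-n$, the dimension-free Buser inequality of Ledoux \cite{Le} gives $h\gg\min(\lambda_1/\sqrt n,\sqrt{\lambda_1})$. Hence $\lambda_k\ll k^2\max(n,\lambda_1)$, and Theorem \ref{Main-first} applies.
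\end{proof}

\section{Appendix: Descent from a subgroup of finite index}
A small eigenvalue for a subgroup may be new, in which case averaging over cosets kills its eigenfunction. It nevertheless forces a fairly small eigenvalue for the larger group.

\begin{prop}\label{Descent}
Let $\Gamma'\subset\Gamma$ have index $m$, and let $\lambda'>0$ be the eigenvalue of a Maass form for $\Gamma'$. Then
\[
\lambda_1(\Gamma)\le\max\big(8(n+\lambda'),\,128m^3\lambda'\big).
\]
\end{prop}
\begin{proof}
We may assume that $\lambda_1=\lambda_1(\Gamma)\ge8(n+\lambda')$ and that the form is real. Its translates $\varphi_1,\dots,\varphi_m$ by representatives of $\Gamma'\backslash\Gamma$ are permuted by $\Gamma$. Put $f^2:=\sum_j|\nabla\varphi_j|^2$ with $f\geq0$, and normalize so that $\int f^2=1$. Then $\int\sum_j\varphi_j^2=1/\lambda'$. The Bochner formula gives $\Delta f\ge-(n+\lambda')f$ on $\{f>0\}$. Hence $\int f^4\le2$ by Lemma \ref{Subsolution}.

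Arrange the values $\varphi_j(x)$ in increasing order. This defines $m$ functions on $M$ whose squared gradients add up to $f^2$ almost everywhere. Let $\Lambda\subset\R$ be the set of their means. By \eqref{Poincare},
\begin{equation}\label{Sorted}
\int\sum_jd(\varphi_j,\Lambda)^2\le1/\lambda_1 .
\end{equation}
Put $\ell:=1/(4m^{3/2}\sqrt{\lambda'})$, let $J$ be the $\ell$-neighbourhood of $\Lambda$, and let $\psi(t):=\int_0^t{\bf 1}_J$. Then $|\psi|\le2m\ell$. Integration by parts and the Cauchy-Schwarz inequality give
\[
\int\sum_j{\bf 1}_J(\varphi_j)|\nabla\varphi_j|^2=\lambda'\int\sum_j\varphi_j\psi(\varphi_j)\le2m^{3/2}\ell\sqrt{\lambda'}=\tfrac12 .
\]
Let $\Omega\subset M$ be the set where some $\varphi_j$ lies outside $J$. We have shown that $\int_\Omega f^2d\mu\ge\frac12$, so $\mu(\Omega)\ge\frac18$. By \eqref{Sorted}, $\mu(\Omega)\le1/(\ell^2\lambda_1)$. Therefore $\lambda_1\le8/\ell^2=128m^3\lambda'$.
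\end{proof}

\end{document}
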